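\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ph}{\varphi}

\title[Relational structures of polynomial profile]{Relational structures of polynomial profile, a conjecture of Pouzet and Thi\'ery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \textbf{profile} of a relational structure, or of a hereditary class of finite structures, counts its finite substructures or members of each size up to isomorphism. For homogeneous structures, that is, for permutation groups, Falque and Thi\'ery proved that a polynomially bounded profile is eventually a quasi-polynomial, and that the associated algebra is finitely generated.

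We remove the homogeneity assumption. We describe the ages of all structures with polynomially bounded profile and finite kernel or bounded arity, and prove the conjecture of Pouzet and Thi\'ery that these profiles are eventually quasi-polynomials. For a hereditary class of arity at most $r$, the profile is either eventually a quasi-polynomial or, up to a polynomial factor, at least the number of partitions of $\lfloor n/(r-1)\rfloor$. This bound is optimal for every $r\geq2$. Finally, we characterize the relational structures whose age algebra is finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A conjecture and a problem of Pouzet and Thi\'ery}

A class of finite relational structures is \textbf{hereditary} if it is closed under isomorphism and induced substructures. Its \textbf{profile} $\ph(n)$ is the number of its $n$-element members up to isomorphism. The main example is the \textbf{age} $\A(R)$ of a structure $R$, made of the finite structures that embed into $R$; its profile is written $\ph_R$. Signatures may be infinite, but \emph{all profiles in this paper are assumed to take finite values}.

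The orbits of a permutation group on tuples are the relations of a homogeneous structure, whose profile counts the orbits on $n$-subsets. Falque and Thi\'ery \cite{FT} classified the closed groups for which this count is bounded by a polynomial, called $P$-oligomorphic. They deduced that the profile is then eventually a quasi-polynomial, which settled a conjecture of Cameron \cite{Cam90}, and that the orbit algebra is finitely generated, which answered a question of Macpherson \cite{Mac}.

Both questions make sense without a group. The \textbf{kernel} of $R$ is the set of points whose removal changes the age. It is finite for the structures that come from oligomorphic groups.

\begin{conjecture}[Pouzet and Thi\'ery \cite{PT1}]\label{conj}
If $R$ has bounded arity or finite kernel, and $\ph_R$ is bounded by a polynomial, then $\ph_R$ is eventually a quasi-polynomial.
\end{conjecture}

One of the two hypotheses is needed: without them, every non-decreasing function $f$ with $1\leq f(n)\leq n+1$ is a profile \cite{Pou}. The orbit algebra also has a general version, Cameron's \textbf{age algebra} \cite{Cam97}. It need not be finitely generated when the profile is polynomial, and Pouzet and Thi\'ery ask for a characterization of the structures for which it is \cite{PT1,PT2}.

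\subsection{Main results}

We prove the conjecture and solve the problem. The ages concerned are described by \emph{templates} (Definition~\ref{def.template}). Roughly, a template is a finite set together with a line of identical finite columns, such that the isomorphism type of a subset does not depend on the order of its traces on the columns. In a finite signature this is a finite amount of data.

\begin{theorem}\label{thm.kernel}
Let $R$ be an infinite structure with finite kernel $F$. Either $\ph_R$ grows faster than every polynomial, or all of the following hold.
\begin{enumerate}
\item $\A(R)$ is the age of a template.
\item There are positive integers $d_1,\dots,d_M$, a permutation group $G$ of degree $M$ preserving them, and a nonempty $G$-stable up-set $U\subseteq\NN^M$ with the following property. Outside a proper hereditary subclass, the isomorphism types in $\A(R)$ are in bijection with the $G$-orbits on $U$, the orbit of $x$ giving a structure of size $|F|+\sum d_ix_i$.
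\item $\ph_R$ is eventually a quasi-polynomial, and $\ph_R(n)\sim an^{M-1}$ for some $a>0$.
\end{enumerate}
\end{theorem}

In bounded arity we treat all hereditary classes, and we determine the size of the jump. Let $p$ be the partition function.

\begin{theorem}\label{thm.arity}
Let $\C$ be a hereditary class of arity at most $r$, where $r\geq2$. Exactly one of the following holds.
\begin{enumerate}
\item $\C$ is a finite union of ages of templates, and $\ph_\C$ is eventually a quasi-polynomial.
\item For some $c$ and all large $n$, we have $\ph_\C(n)\geq n^{-c}\,p(\lfloor n/(r-1)\rfloor)$.
\end{enumerate}
\end{theorem}

The bound is optimal up to the polynomial factor. Take on $\NN$ the $r$-ary relation made of the tuples $(j,j+1,\dots,j+r-1)$ with $j$ a multiple of $r-1$. An $n$-element substructure is a disjoint union of paths and isolated points, and is classified by the numbers of tuples in its paths. The profile is therefore superpolynomial and at most $(n+1)\,p(\lfloor n/(r-1)\rfloor)$.

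\begin{theorem}\label{thm.algebra}
The age algebra of an infinite structure $R$ is finitely generated if and only if $R$ has finite kernel and polynomially bounded profile, and
\begin{equation}\tag{$*$}
\ph_{R'}=O(\ph_{R'-D})
\end{equation}
for every infinite structure $R'$ with $\A(R')\subseteq\A(R)$ and every finite subset $D$ of $R'$.
\end{theorem}

Homogeneous structures of polynomial profile satisfy $(*)$. Our theorems thus contain Cameron's conjecture and the answer to Macpherson's question (Corollary~\ref{cor.groups}), and their proofs use no result on primitive groups. We do not reprove the classification of the groups themselves, nor the Cohen--Macaulay property obtained in \cite{FT}. The latter fails for some finitely generated age algebras \cite{PT1}.

\subsection{Connections with earlier work}

Besides the homogeneous case, Conjecture~\ref{conj} was known for graphs \cite{BBSS}, tournaments \cite{BP}, and structures with a finite monomorphic decomposition \cite{PT1}, which include the ordered structures of polynomial profile \cite{OP}. Finite generation was characterized in \cite{PT2} for structures with a finite monomorphic decomposition. For graphs, Balogh, Bollob\'as, Saks and S\'os \cite{BBSS} proved the jump from polynomial growth to $p(n)$, with no polynomial loss.

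For groups, Braunfeld \cite{Bra} found the further jumps in the subexponential range, and Bodor \cite{Bod} extended the classification of \cite{FT} to all profiles below $2^n$ divided by any polynomial. These results concern $\omega$-categorical structures. Braunfeld asks whether such jumps persist for hereditary classes in a finite signature, and Theorem~\ref{thm.arity} determines the first one.

In general arity, the closest result is due to Pouzet (see \cite{Pou}). Under the hypothesis of bounded arity or finite kernel, a profile either has polynomial growth or exceeds every polynomial, and in the first case the structure is \emph{almost multichainable}. Our arrays are his multichains. The use of kernels, Ramsey's theorem and minimal hereditary classes also comes from his work and from \cite{PT1}. We include proofs of what we need, since we require stronger statements.

\subsection{Structure of the paper}

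Section~\ref{sec.prelim} introduces arrays and templates, and shows that an array which is not commutative has exponential profile. Section~\ref{sec.kernel} decomposes the subsets of a commutative array into atoms and proves Theorem~\ref{thm.kernel}. Section~\ref{sec.threads} reduces hereditary classes of bounded arity to arrays, and Section~\ref{sec.jump} completes the proof of Theorem~\ref{thm.arity}. Section~\ref{sec.algebra} deals with the age algebra.

\section{Preliminaries}\label{sec.prelim}

\subsection{Profiles and kernels}

Substructures are always induced. A \textbf{local isomorphism} is an isomorphism between two substructures, and it is \textbf{over} $Y$ if it is the identity on $Y$. For a finite subset $Y$ of $R$, let $R/Y$ be the structure on $R-Y$ whose relations are obtained by substituting points of $Y$ for some arguments in the relations of $R$. Its local isomorphisms correspond to those of $R$ over $Y$. Its arity is at most that of $R$, and
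\begin{equation}\label{eq.constants}
\ph_{R/Y}(n)\leq (n+|Y|)^{|Y|}\,\ph_R(n+|Y|).
\end{equation}

We use three classical facts.
\begin{itemize}
\item The profile of an infinite structure is non-decreasing (Pouzet, see \cite{Pou}).
\item (Dickson's lemma.) In $\NN^k$ there is no infinite antichain and no infinite strictly decreasing chain of down-sets. Every down-set is a finite union of \emph{boxes}, that is, products of finite or infinite initial intervals.
\item (Hardy and Ramanujan \cite{HR}.) $\log p(n)=\pi\sqrt{2n/3}+O(\log n)$.
\end{itemize}
By the last one, subtracting $O(\sqrt n\log n)$ from $n$ changes $p(n)$ by at most a polynomial factor. Hence all our lower bounds pass from $R/Y$ to $R$.

\begin{lemma}\label{lem.kernel}
Suppose that $R$ has finite kernel $F$.
\begin{enumerate}
\item Every structure with the same age has a kernel of size $|F|$.
\item There is a finite substructure $B\supseteq F$ of $R$ such that, whenever $R'\supseteq B$ has the same age as $R$, every embedding of $B$ into $R'$ maps $F$ onto $F$.
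\item Every finite subset of $R$ containing $F$ has arbitrarily many copies over $F$ that are pairwise disjoint outside $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P$ embeds into $X$, let $Z_X(P)$ be the intersection of all copies of $P$ in $X$. It shrinks as $X$ grows. If $R'$ has the age of $R$, its kernel is the union of the sets $Z_{R'}(P)$, and $|Z_{R'}(P)|$ is the minimum of $|Z_X(P)|$ over $X\in\A(R)$. Given $P_1,\dots,P_m$, choose a finite $B\subseteq R$ with $Z_B(P_i)=Z_R(P_i)$ for all $i$. By cardinality, any embedding of $B$ into $R'$ maps $Z_R(P_i)$ onto $Z_{R'}(P_i)$. This gives (1), and it gives (2) when the $Z_R(P_i)$ cover $F$.

By cardinality again, a substructure of $R$ with the same age has kernel $F$. By induction, $R-D$ has the age of $R$ for every finite $D$ disjoint from $F$. Consider the permutations of $F$ that extend to an embedding of $X$ into $R-D$ for all finite $X\supseteq F$ and all such $D$. By (2) and the finiteness of $F$ there is at least one. They are closed under composition, so the identity is among them. This gives (3).
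\end{proof}

\subsection{Arrays and templates}

\begin{definition}
An \textbf{array} is a structure $S$ on a set $F\sqcup(K\times\QQ)$, with $F$ finite and $K$ at most countable, such that every increasing bijection of $\QQ$, acting on the second coordinate and fixing $F$, is an automorphism. We call $F$ its \textbf{finite part} and the sets $K\times\{q\}$ its \textbf{columns}.
\end{definition}

A \textbf{letter} is a nonempty finite subset of $K$. A finite subset of $K\times\QQ$ spells a word, the sequence of its nonempty traces on the columns. Sets spelling the same word are isomorphic over $F$. We therefore treat a word $w$ as such a set, and speak of its points, subsets, columns and size $|w|$. Let $S(w)$ be the substructure on $F\cup w$.

A \textbf{context} is a pair of words $Y=(y,z)$. We put $Y[w]=ywz$, and also write $Y$ for the set of points of $y$ and $z$. Keeping in $S/(F\cup Y)$ only the columns between $y$ and $z$ gives an array $S_Y$ with empty finite part. Write $u\approx v$ if $S(Y[u])$ and $S(Y[v])$ are isomorphic over $F\cup Y$ for every context $Y$. This relation is compatible with concatenation.

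\begin{definition}\label{def.template}
An array is \textbf{commutative} if $ab\approx ba$ for all letters $a,b$. An \textbf{alphabet} is a set $J$ of letters closed under taking nonempty subsets. Let $\A(S,J)$ be the class of structures that embed into $S(w)$ for some word $w$ over $J$. A \textbf{template} is a pair $(S,J)$ with $S$ commutative and $J$ finite, and $\A(S,J)$ is its \textbf{age}.
\end{definition}

The class $\A(S,J)$ is indeed the age of a substructure of $S$ with kernel inside $F$: use each letter of $J$ in infinitely many columns. Each of its members is determined by a subset of $F$ and by a vector in $\NN^J$ counting the occurrences of each letter. Its profile is thus bounded by a polynomial.

\begin{example}
Let $F=\emptyset$ and $K=\{1,2\}$. Joining $(1,q)$ to $(2,q)$ gives an infinite matching, which is commutative. It stays commutative if we add the relation made of the tuples $((1,q),(2,q),(1,q'),(2,q'))$ with $q<q'$, because this relation only sees complete columns. In any structure with the resulting age, the edges are linearly ordered, so the automorphism group has at least $2^m$ orbits on subsets of size at most $2m$. Templates therefore go beyond the structures with a $P$-oligomorphic group.
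\end{example}

\begin{lemma}\label{lem.wqo}
Let $\C$ be a finite union of ages of templates. Then so is every hereditary subclass of $\C$. Moreover, $\C$ has no infinite antichain for embeddability and no infinite strictly decreasing chain of hereditary subclasses.
\end{lemma}

\begin{proof}
The members of $\C$ are parametrized by finitely many sets $\NN^J$, in an order-preserving way, so Dickson's lemma gives the second statement. A hereditary subclass corresponds to finitely many boxes. The structures in a box generate the age of a template: put the columns given by the bounded coordinates into the finite part, and take the alphabet generated by the other letters.
\end{proof}

\begin{lemma}\label{lem.ramsey}
An infinite structure $R$ with finite kernel $F$ has the same age as an array $S$ with finite part $F$. Moreover, there is a word $w_0$ such that every embedding of $S(w_0)$ into $S$ maps $F$ onto $F$.
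\end{lemma}

\begin{proof}
Choose nonempty finite sets $K_1\subseteq K_2\subseteq\cdots$ in $R-F$ such that $F\cup K_1$ contains the set $B$ of Lemma~\ref{lem.kernel}, and every member of the age embeds into some $F\cup K_n$. Take many disjoint copies of $K_n$ over $F$. By Ramsey's theorem we may select $n$ of them such that, for each $m\leq n$, all increasing $m$-tuples of copies carry the same labelled structure over $F$. The colourings are finite because the profile is. By K\"onig's lemma these structures have a limit, which is an array with $K=\bigcup K_n$ and the age of $R$. Take for $w_0$ the letter $K_1$.
\end{proof}

\subsection{Arrays that are not commutative}

For finite $K$, the next proposition answers Pouzet's question \cite{Pou} whether an almost multichainable structure has polynomial or exponential profile.

\begin{proposition}\label{prop.exp}
If an array $S$ is not commutative, then $\ph_S(n)\geq\gamma^n$ for some $\gamma>1$ and all large $n$.
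\end{proposition}

\begin{proof}
Choose letters with $ab\not\approx ba$ and $h=|a|+|b|$ minimal, say $|a|\leq|b|$. Replacing $S$ by some $S_Y$, we may assume that $F=\emptyset$ and that $P=S(ab)$ is not isomorphic to $S(ba)$. Adjacent letters of total size less than $h$ can still be exchanged. So the isomorphism type of a word of size $h$ with at least three letters does not depend on their order.

Consider the words $w$ in $a$ and $b$ with prescribed numbers of each letter. For a subset $U$ of $w$ of size $|b|$, let $d(U)$ be the number of copies of $P$ in $w$ containing $U$. Call \emph{shape} of $U$ the multiset of pairs (letter of the column, trace of $U$) over the columns meeting $U$. There are boundedly many shapes. The number of copies of $P$ that contain $U$ and meet at least three columns depends only on the shape. Counting the remaining copies gives three cases.
\begin{itemize}
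\item If $U$ meets at least two columns, boundedly many copies remain. So $d(U)$ lies in a set $\Omega$ of bounded size which does not depend on $w$.
\item If $U$ is a $b$-column preceded by $i$ letters $a$ and $j$ letters $b$, then $d(U)=c+i+\lambda j$. Indeed, an $a$-column completes $U$ to a copy of $P$ exactly when it lies on the left, and the contribution of another $b$-column depends only on its side. Here $c$ does not depend on $w$ or $U$, and $\lambda$ depends only on $S,a,b$.
\item If $U$ is an $a$-column, which requires $|a|=|b|$, then similarly $d(U)=c'-j$, where $j$ letters $b$ precede $U$.
\end{itemize}
Fix an even $\ell>|\lambda|$ and take $w=a^{\ell_1}b\,a^{\ell_2}b\cdots a^{\ell_{2m}}b$, where $m$ of the exponents equal $\ell$ and the others equal $2\ell$. The values of $d$ on the $b$-columns are strictly increasing, and their set determines $w$. The values on the $a$-columns come with even multiplicities. Outside $\Omega$, the values on the $b$-columns are therefore exactly the values that $d$ takes an odd number of times, and these form an isomorphism invariant. So at most $2^{|\Omega|}$ of our $\binom{2m}{m}$ words share an isomorphism type. Their size is linear in $m$, and the profile is non-decreasing.
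\end{proof}

\section{Classification in the case of a finite kernel}\label{sec.kernel}

In this section $S$ is a commutative array and $J$ an alphabet. The order of letters no longer matters, so we write words additively. We first show that words factor uniquely into atoms, and then that an isomorphism between large words can only permute the atoms.

\subsection{The monoid of atoms}

For words over $J$, write $u\equiv v$ if $S(x+u)$ and $S(x+v)$ are isomorphic over $F$ for every word $x$ over $J$. Unlike $\approx$, which implies it, this relation does not require the isomorphism to fix $x$. It is a congruence preserving size, and it is the same for $S$ and $S/F$. Let $\W(J)$ be the quotient monoid. We call its elements \textbf{classes}, and its nonzero indecomposable elements the \textbf{atoms} of $J$. A subset whose class is an atom lies in a single column. Let $N_\alpha(u)$ be the number of subsets of $u$ in the class $\alpha$.

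\begin{lemma}\label{lem.atoms}\leavevmode
\begin{enumerate}
\item Given finitely many pairs $u\not\equiv v$, a single word $x$ witnesses all of them.
\item $N_\alpha(u)$ depends only on the class of $u$.
\item $\W(J)$ is the free commutative monoid on the atoms.
\item If $J$ has infinitely many atoms, its finite subalphabets have arbitrarily many.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $F=\emptyset$. Let $c_P(x)$ be the number of copies of $P$ in $S(x)$. Then $S(x)\cong S(y)$ if and only if $c_P(x)=c_P(y)$ for all $P$. On a finite subalphabet, $c_P$ is a polynomial in the multiplicities of the letters: it is a finite sum of products of multinomial coefficients, which count the ways to choose traces on the columns.

(1) On a large enough finite subalphabet, each pair gives a nonzero polynomial $c_P(x+u)-c_P(x+v)$. Choose $x$ where none of them vanishes.

(2) Let $g_P(x,u)$ count the subsets $u'$ of $u$ with $S(x+u')\cong P$. Summing $g_P(x',u)$ over the subsets $x'$ of $x$ gives $c_P(x+u)$. If $u\equiv v$, induction on $|x|$ yields $g_P(x,u)=g_P(x,v)$. Now use (1) to choose $x$ separating the distinct classes of subsets of $u$ and $v$.

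(3) The atoms generate, by induction on size. For an atom $\alpha$, the function $N_\alpha$ is additive. Moreover $N_\alpha(\alpha)=1$, and $N_\alpha(\beta)=0$ if $\beta\neq\alpha$ and $|\beta|\leq|\alpha|$. So the matrix $(N_\alpha(\beta))$ is unitriangular, and there is no relation between atoms.

(4) Take letters representing $M$ distinct atoms, and a finite subalphabet $J_0$ containing them. The linear relations between their classes in the free monoid $\W(J_0)$ form a subspace of $\QQ^M$. These subspaces decrease as $J_0$ grows, and their intersection is zero by (3). Hence one of them is zero, and that $J_0$ has at least $M$ atoms.
\end{proof}

If a subalphabet $J_0$ contains a representative of each atom of $J$, then every word over $J$ is equivalent to a word over $J_0$. Thus $\W(J_0)=\W(J)$ and $\A(S,J_0)=\A(S,J)$.

\subsection{Isomorphisms between large structures}\label{sub.large}

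Let now $(S,J)$ be a template with atoms $\alpha_1,\dots,\alpha_M$, where $M\geq1$, represented by letters $a_1,\dots,a_M$ of sizes $d_1,\dots,d_M$. Identify $\W(J)$ with $\NN^M$, and write $S(x)=S(a_1^{x_1}\cdots a_M^{x_M})$.

Order the atoms by $\alpha\preceq\beta$ if $N_\alpha(\beta)>0$, and call the maximal ones \textbf{top} atoms. If $\alpha_i$ is a top atom, then $N_{\alpha_i}(x)=x_i$. Say that $x$ is \textbf{$L$-large} if $x_i\geq L$ for each top atom $\alpha_i$. In that case $S(x)$ contains a set of any prescribed class of size at most $h$, avoiding any $L-h$ prescribed columns.

Let $G$ be the group of permutations $\sigma$ of the atoms that preserve $\preceq$ and satisfy $S(\sigma x)\cong S(x)$ for all $x$. Call the template \textbf{normal} if, for some word $w_0$ over $J$, every embedding of $S(w_0)$ into $S$ maps $F$ onto $F$. This holds trivially when $F=\emptyset$.

\begin{proposition}\label{prop.rigid}
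For a normal template there is $L$ such that, for $L$-large $x$ and $y$, we have $S(x)\cong S(y)$ if and only if $y\in Gx$.
\end{proposition}

\begin{proof}
There are finitely many permutations of the atoms. So we can choose $h\geq\max d_i$ such that any $\sigma$ satisfying $S(\sigma u)\cong S(u)$ for $|u|\leq h$ satisfies it for all $u$. Let $u_0$ be a word separating all classes of size at most $h$, as in Lemma~\ref{lem.atoms}(1). Take $L$ large with respect to $h$, $|u_0|$ and $|w_0|$.

Let $\theta\colon S(x)\to S(y)$ be an isomorphism. By normality $\theta(F)=F$. Call two sets \emph{apart} if no column meets both; the class of their union is then the sum of their classes.

Let $Z,Z'$ be subsets of $S(x)-F$ of size at most $h$ and of the same class. The columns meeting $Z\cup Z'$ contain at most $2h^2$ points. Choose in $S(y)$ a set $Y$ of class $u_0$ that is apart from the images of these points. Then $Y$ is apart from $\theta Z$ and $\theta Z'$, and $\theta^{-1}Y$ is apart from $Z$ and $Z'$. Hence $F\cup\theta^{-1}Y\cup Z$ and $F\cup\theta^{-1}Y\cup Z'$ are isomorphic over $F$, and so are their images. By the choice of $u_0$, the sets $\theta Z$ and $\theta Z'$ have the same class.

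The same argument applies to $\theta^{-1}$, so $\theta$ induces a permutation $\sigma$ of the classes of size at most $h$. It is additive, since we can choose representatives that are apart and whose images are apart. It therefore comes from a permutation of the atoms. Restricting $\theta$ shows that $N_{\sigma\alpha}(\sigma\beta)=N_\alpha(\beta)$ for all atoms, and that $S(\sigma u)\cong S(u)$ for $|u|\leq h$. Thus $\sigma\in G$. Finally, $N_{\sigma\alpha}(y)=N_\alpha(x)=N_{\sigma\alpha}(\sigma x)$ for every atom $\alpha$, so $y=\sigma x$ by unitriangularity. The converse holds by the definition of $G$.
\end{proof}

\begin{corollary}\label{cor.large}
The age $\A$ of a normal template with $M\geq1$ atoms has $\Theta(n^M)$ isomorphism types of size at most $n$. It has a proper hereditary subclass $\A'$ which contains every $S(x)$ with $x$ not $L$-large, and such that every member of $\A\setminus\A'$ is isomorphic to some $S(x)$.
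\end{corollary}

\begin{proof}
The count follows from Proposition~\ref{prop.rigid}. For $f\in F$, the members of $\A$ that embed into $S-f$ form a hereditary subclass, which omits $S(w_0)$. For a top atom $\alpha_i$, the substructures of the $S(x)$ with $x_i<L$ form a hereditary subclass with $O(n^{M-1})$ types of size at most $n$. Let $\A'$ be the union of these finitely many proper subclasses. It is proper because an age is directed: any two of its members embed into a third.
\end{proof}

\subsection{Classification and quasi-polynomiality}

\begin{proposition}\label{prop.normal}
Let $R$ be infinite with finite kernel $F$. Either $\ph_R$ grows faster than every polynomial, or $\A(R)$ is the age of a normal template with finite part $F$.
\end{proposition}

\begin{proof}
Take the array $S$ of Lemma~\ref{lem.ramsey}. By Proposition~\ref{prop.exp} we may assume that it is commutative. If the alphabet of all letters has infinitely many atoms, then $S/F$ contains templates with arbitrarily many atoms. By Corollary~\ref{cor.large}, monotonicity and \eqref{eq.constants}, $\ph_R$ then grows faster than every polynomial. Otherwise, take for $J$ the alphabet generated by representatives of the atoms and by the letters of $w_0$.
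\end{proof}

\begin{proposition}\label{prop.quasi}
If $\C$ is a finite union of ages of templates, then $\ph_\C$ is eventually a quasi-polynomial.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.wqo} we may argue by Noetherian induction, and assume the statement for all proper hereditary subclasses. We may also assume that $\C$ has arbitrarily large members. Write $\C=\A_1\cup\dots\cup\A_q$ as an irredundant union of ages of templates, where $\A_1$ has arbitrarily large members. By Proposition~\ref{prop.normal}, $\A_1$ is the age of a normal template. Let $\A'\subsetneq\A_1$ be given by Corollary~\ref{cor.large}, and put $\C'=\A'\cup\A_2\cup\dots\cup\A_q$. Since $\A_1$ is directed, $\C'\neq\C$.

The set $U=\{x\in\NN^M\mid S(x)\notin\C'\}$ is a $G$-stable up-set of $L$-large vectors. By Proposition~\ref{prop.rigid}, the isomorphism types in $\C\setminus\C'$ correspond to the $G$-orbits on $U$. Give the variable $t_i$ degree $d_i$. The orbit sums of the monomials $t^x$ with $x\in U$ form a basis of a homogeneous ideal of the finitely generated algebra $\QQ[t_1,\dots,t_M]^G$. The Hilbert function of this ideal is eventually a quasi-polynomial. Shifted by $|F|$, it equals $\ph_\C-\ph_{\C'}$.
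\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.kernel}]
Proposition~\ref{prop.normal} gives (1). Proposition~\ref{prop.rigid} and Corollary~\ref{cor.large} give (2), with $U=\{x\mid S(x)\notin\A'\}$. The profile is eventually a quasi-polynomial by Proposition~\ref{prop.quasi}. Its leading coefficient is constant because the profile is non-decreasing, and its degree is $M-1$ by Corollary~\ref{cor.large}.
\end{proof}

\section{Hereditary classes of bounded arity}\label{sec.threads}

In this section and the next, all relations have arity at most $r$, with $r\geq2$. A bijection is then an isomorphism as soon as its restrictions to sets of at most $r$ points are. We use this to recognize templates inside finite structures.

\subsection{Threads}

\begin{definition}
A \textbf{thread} of a finite structure $X$ is a sequence of pairwise disjoint tuples of distinct points, called \textbf{cells}, all of the same length, called the \textbf{width}. We require that, for consecutive cells $t$ and $t'$, the map $t\mapsto t'$ extended by the identity is an isomorphism from $X-t'$ to $X-t$. We say that $X$ is \textbf{$(k,s)$-threaded} if it can be partitioned into at most $k$ threads of width at most $s$. A class is \textbf{tame} if all its members are $(k,s)$-threaded for some fixed $k$ and $s$, and \textbf{wild} otherwise.
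\end{definition}

A single tuple is a thread, and so is an interval of a thread. In a word, a \textbf{run} of consecutive equal letters is a thread. By moving one cell at a time, we see that any increasing map between two sets of cells of a thread, extended by the identity outside the thread, is a local isomorphism. We call this \textbf{sliding}.

\begin{proposition}\label{prop.tame}
A hereditary class is tame if and only if it is a finite union of ages of templates.
\end{proposition}

\begin{proof}
A member of $\A(S,J)$ consists, up to isomorphism, of at most $|F|$ points and $|J|$ runs. This gives one direction.

Conversely, let $\C$ be tame. Attach to each threaded member the labelled substructure on the first $r$ cells of each thread, or on all its cells if there are fewer. There are finitely many such \emph{skeletons}. By sliding, a member is determined by its skeleton and by the numbers of further cells in its threads. So $\ph_\C$ is bounded by a polynomial.

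For a given skeleton, the vectors of these numbers that occur in $\C$ form a down-set, hence a finite union of boxes. Given a box, put the threads of bounded length into a finite part, index the cells of each other thread by $\QQ$, and define the relations by sliding. We obtain an array with finite $K$, whose age lies in $\C$ and contains the structures of the box. It is commutative by Proposition~\ref{prop.exp}.
\end{proof}

The next lemma says that if many small deletions make a structure simple, then it was already simple.

\begin{lemma}\label{lem.deletion}
For all $s$ and $d$ there is $C=C(r,s,d)$ with the following property. Let $D_1,\dots,D_m$ be disjoint subsets of $X$ of size at most $d$, with $m>r+rks(r+d)$. Suppose that $X-D_i$ is $(k,s)$-threaded for $i\leq r$ and $(k',s')$-threaded for $i>r$. Then $X$ is $(k'+C,s')$-threaded.
\end{lemma}

\begin{proof}
Fix thread partitions of $X-D_1,\dots,X-D_r$. Their threads with fewer than $r+d$ cells contain at most $rks(r+d)$ points in all. So some $D=D_j$ with $j>r$ avoids them. For each $i\leq r$ and each point of $D$, mark $r+d$ consecutive cells in the partition of $X-D_i$, one of which contains that point. Let $W$ be the union of the marked cells and of $D_1,\dots,D_r$. Its size is bounded in terms of $r,s,d$.

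Let $t,t'$ be consecutive cells of a thread of $X-D$, both disjoint from $W$. Let $\pi$ be the map $t\mapsto t'$ extended by the identity. We claim that $\pi$ is an isomorphism from $X-t'$ to $X-t$. Take $Z\subseteq X-t'$ with $|Z|\leq r$. If $Z$ avoids $D$, then $\pi$ is a local isomorphism on $Z$.

Otherwise $Z$ avoids $D_i$ for some $i\leq r$. The marked cells of $X-D_i$ form intervals, and each maximal interval has at least $r$ cells disjoint from $D$. Sliding within these intervals gives a local isomorphism $\sigma$, defined on $Z\cup\pi Z$, which is the identity outside $W$ and sends $Z\cap W$ into $W-D$. On $Z$ we have $\pi=\sigma^{-1}\pi\sigma$. Since $\sigma Z$ avoids $D$, this is a composite of local isomorphisms, which proves the claim.

Now cut the $k'$ threads of $X-D$ around each cell meeting $W$, and make each point of $D$ a thread. This partitions $X$ into at most $k'+2|W|+d$ threads.
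\end{proof}

\subsection{Reduction to arrays}

\begin{proposition}\label{prop.wild}
Every wild hereditary class $\C$ contains the age of an array which is itself wild.
\end{proposition}

\begin{proof}
We first find a minimal wild hereditary subclass. Let $\D$ be the intersection of a chain of wild hereditary subclasses, and suppose that $\D$ is tame. Let $\D^+$ consist of the members of $\C$ whose proper substructures all lie in $\D$. This class is hereditary, and it is tame by Lemma~\ref{lem.deletion} with $d=1$. The minimal members of $\C\setminus\D$ form an antichain in $\D^+$, so there are finitely many of them by Proposition~\ref{prop.tame} and Lemma~\ref{lem.wqo}. Some class of the chain omits them all and therefore equals $\D$, a contradiction. So Zorn's lemma applies.

A minimal wild class is not the union of two proper hereditary subclasses. It is therefore directed, and is the age of an infinite structure $R$. Suppose that the kernel of $R$ is infinite. For each point $z$ of the kernel, $\A(R-z)$ is tame by minimality. Choose $z_1,\dots,z_r$ in the kernel, and $(k,s)$ that works for all of them. Then choose further points $z_{r+1},\dots,z_m$ of the kernel, with $m>r+rks(r+1)$, and $(k',s')$ that works for these. By Lemma~\ref{lem.deletion}, the finite substructures containing $z_1,\dots,z_m$ are $(k'+C,s')$-threaded. Deleting a point adds at most two threads, so $\A(R)$ is tame, a contradiction. Hence the kernel is finite, and Lemma~\ref{lem.ramsey} applies.
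\end{proof}

\section{The jump to the partition function}\label{sec.jump}

This section is devoted to the following statement.

\begin{proposition}\label{prop.jump}
Let $S$ be a commutative array of arity at most $r$ whose alphabet of all letters has infinitely many atoms. Then, for some $c$ and all large $n$,
\begin{equation}\label{eq.bound}
\ph_S(n)\geq n^{-c}\,p(\lfloor n/(r-1)\rfloor).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.arity}]
If $\C$ is tame, apply Propositions~\ref{prop.tame} and~\ref{prop.quasi}. Otherwise $\C$ contains the wild age of an array $S$. If $S$ is not commutative, apply Proposition~\ref{prop.exp}. If it is commutative, it has infinitely many atoms, since its age is not that of a template; apply the upcoming proof of Proposition~\ref{prop.jump}. The two alternatives exclude each other.
\end{proof}

Replacing $S$ by $S/F$, \textbf{we assume in the rest of this section that $F=\emptyset$}. Partitions will be encoded in one of two ways: by the sizes of large connected letters, or by the multiplicities of many small atoms.

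\subsection{Connected letters}

A \textbf{replacement} is a bijection between two words $u$ and $v$ which, extended by the identity, is an isomorphism $S(Y[u])\to S(Y[v])$ for every context $Y$. Replacements can be composed, inverted, restricted and concatenated.

If a bijection is not a replacement, it fails on a set with at most $r-1$ points in the context. There are finitely many bijections, and contexts can be concatenated. Hence $u\approx v$ if and only if there is a replacement from $u$ to $v$. Moreover, finitely many pairs $u\not\approx v$ can be separated by a single context whose letters have size less than $r$.

A nonempty word is \textbf{connected} if it is not $\approx$ to a word with two or more letters. It is then a letter, and replacements preserve the connectedness of subsets. Given $u$, choose $v\approx u$ with as many letters as possible. The maximal connected subsets of $v$ are its columns. So the maximal connected subsets $c_1,\dots,c_m$ of $u$, its \textbf{components}, partition $u$. In particular, the union of two intersecting connected sets is connected. Composing a replacement $u\to v$ with the inverses of its restrictions to the $c_i$, we see that the obvious bijection $u\to c_1\cdots c_m$ is a replacement, for a suitable order of the components.

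Two letters $a,b$ \textbf{commute strictly} if the bijection $ab\to ba$ that exchanges the two columns is a replacement. Connected letters of different sizes commute strictly. Indeed, a replacement $ab\to ba$ must send $a$ to $a$ and $b$ to $b$, and we can compose it with the inverses of its two restrictions. A connected letter is \textbf{loose} if it commutes strictly with every connected letter. By decomposition into components, a letter whose components are loose commutes strictly with every letter.

\begin{lemma}\label{lem.connected}
Let $a$ be a connected letter.
\begin{enumerate}
\item Every connected proper subset of $a$ is loose.
\item If $|a|\geq r$, then $a$ is loose.
\item For each partition of $a$ into two nonempty parts $a',a''$, some connected subset of size at most $r$ meets both parts.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c\subsetneq a$ and $b$ be connected. If $|b|\neq|c|$, they commute strictly. If $|b|=|c|$, then $b$ commutes strictly with $a$, and hence with $c$ by restriction.

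(2) A set of at most $r$ points either equals $a$ or meets $a$ in a proper subset, whose components are loose by (1). In both cases, exchanging $a$ with an adjacent column is a local isomorphism on this set.

(3) Suppose not; then $|a|>r$. For $Z\subseteq a$ with $|Z|\leq r$, the components of $Z$ are loose and each lies in one part. So the obvious bijection $Z\to(Z\cap a')(Z\cap a'')$ is a replacement. By the bound on the arity, so is $a\to a'a''$. This contradicts connectedness.
\end{proof}

\begin{lemma}\label{lem.fewloose}
Suppose that the loose letters of size less than $r$ fall into finitely many $\approx$-classes. Then so do the loose letters of any given size $s$.
\end{lemma}

\begin{proof}
Let $s\geq r$, and enumerate each loose letter $a$ of size $s$ by $1,\dots,s$. A subset of $a$ of size less than $r$ is $\approx$ to a word in loose letters of size less than $r$. So there are finitely many possibilities for it, up to a replacement respecting the enumeration. Record these possibilities for all such subsets, together with the labelled structure on $a$. This takes finitely many values. If two letters give the same record, the bijection between them is a replacement, since a set of at most $r$ points either lies in $a$ or meets $a$ in fewer than $r$ points.
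\end{proof}

\begin{lemma}\label{lem.manyloose}
Let $J$ be the alphabet of all letters of size less than $r$. If $a,b\in J$ are loose and $a\not\approx b$, then $a$ and $b$ have different classes in $\W(J)$.
\end{lemma}

\begin{proof}
Suppose that $a\equiv b$, so that $|a|=|b|$. The subsets of size $|a|$ of the words $a^kb^k$ spell finitely many words: $a$, $b$, and words with several letters. Choose a context $Y$ over $J$ separating $a$ from all the others. In $X=S(Y[a^kb^k])$, the subsets of $X-Y$ isomorphic to $a$ over $Y$ are then exactly the $k$ columns of the run $a^k$. Call them the $a$-columns.

We have $X\cong S(Y[a^{2k}])$. In the latter structure, any two of the $2k$ middle columns are exchanged by an automorphism fixing all other points, because $a$ is loose. So $X-Y$ contains at least $2k-|Y|$ disjoint sets $A_i$ of size $|a|$, any two of which are exchanged in this way. These automorphisms fix $Y$, so they permute the $a$-columns.

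The $A_i$ miss at most $|a||Y|$ points of $X-Y$. For large $k$, some $a$-column $Z$ thus lies in their union. If $Z$ met two of them, exchanging one of the two with an $A_i$ disjoint from $Z$ would produce another $a$-column meeting $Z$, which is absurd. Hence $Z$ is one of the $A_i$, and so every $A_i$ is an $a$-column. This gives $2k-|Y|\leq k$, which is false for large $k$.
\end{proof}

\subsection{Large connected letters}

\begin{proposition}\label{prop.big}
Suppose that the loose letters of size less than $r$ fall into finitely many $\approx$-classes, and that there are arbitrarily large connected letters. Then \eqref{eq.bound} holds.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.fewloose}, the words of size at most $r$ whose components are loose fall into finitely many $\approx$-classes. Choose a context $Y$ separating these classes.

Let $\nu=\lfloor n/(r-1)\rfloor$. By Lemma~\ref{lem.connected}(3), a large enough connected letter contains connected proper subsets $b_1\subsetneq\dots\subsetneq b_\nu$ with $|b_j|\leq j(r-1)$. To a partition $\lambda$ of $\nu$, associate the word $b_{\lambda_1}b_{\lambda_2}\cdots$, of size at most $n$. All connected subsets of these words are loose, by Lemma~\ref{lem.connected}(1).

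An isomorphism in $S_Y$ between two such words therefore preserves the $\approx$-classes of the subsets of size at most $r$, and in particular their connectedness. By Lemma~\ref{lem.connected}(3), the columns are the connected components of the hypergraph of connected subsets of size at most $r$. So the isomorphism preserves the columns, and the two partitions coincide. Thus $(n+1)\ph_{S_Y}(n)\geq p(\nu)$, and we conclude by \eqref{eq.constants}.
\end{proof}

\subsection{Many small atoms}

Let $J$ be an alphabet with infinitely many atoms and only finitely many letters of size at least $r$. Let $s$ bound the sizes of its letters, and put $L_0=(6s+1)(r+1)$. The constants in this subsection depend only on $r$ and $J$. We shall use a finite subalphabet $J_0$, with the notation of Subsection~\ref{sub.large}, and words $S(x)$ with all $x_i\geq L_0$. The threshold of Proposition~\ref{prop.rigid} depends on $J_0$, so we need a uniform substitute.

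A \textbf{row} of $S(x)$ is the set of points of one run that have a given coordinate in $K$. Two subsets $A,A'$ of size at most $s$ of a structure $X$ are \textbf{close} if some isomorphism $X-A\to X-A'$ moves at most $2s$ points.

\begin{lemma}\label{lem.close}
Let $X=S(x)$ with all $x_i\geq L_0$.
\begin{enumerate}
\item If $A$ and $A'$ are close, then $X-A$ and $X-A'$ have the same class in $\W(J_0)$.
\item In the graph that joins close points, each connected component is a union of rows of a single run. The way the rows are grouped does not depend on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call a column \emph{touched} if it contains a point of $A\cup A'$, a moved point or the image of one. At most $6s$ columns are touched, so each run has a stretch of $r$ consecutive untouched columns. Insert any number of columns in each of these stretches. The isomorphism extends by the identity, since any $r$ points can be slid back to the original columns. So $X-A$ and $X-A'$ stay isomorphic after adding any $z\in\NN^M$. Every word over $J_0$ is equivalent to such a $z$, which proves (1).

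(2) Corresponding points in consecutive columns of a run are close, by commutativity. Deleting a point from an $a_i$-column replaces $\alpha_i$ by smaller atoms, so the class of the result determines $i$. By (1), close points thus lie in the same run.

Finally, an isomorphism witnessing closeness survives the deletion of untouched columns. Shorten each maximal untouched stretch to at most $r$ columns, keeping one of length $r$ in each run. All runs now have length at most $L_0$, and we can lengthen them at will as in (1). So two rows joined by an edge for one $x$ are joined for every $x$.
\end{proof}

\begin{lemma}\label{lem.intermediate}
For each $k\geq1$, some finite subalphabet of $J$ has $M$ atoms, with $k<M$ and $M=O(k)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.atoms}(4) we can choose $J_0$ with $M>k$ atoms and $M$ minimal. Let $m$ be the number of its top atoms. Each atom is the class of a subset of a top one, so $M\leq2^sm$.

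Let $X=S(L_0,\dots,L_0)$. For a top atom $\alpha_j$, let $D_j$ be the $j$-th run; its size is at most $d=sL_0$. Consider the alphabet generated by the $a_i$ with $i\neq j$. As $\alpha_j$ is a top atom, these $M-1$ letters generate the monoid of that alphabet. By minimality it has at most $k$ atoms, so $X-D_j$ is $(k,s)$-threaded.

If $m\leq r+rks(r+d)$, we are done. Otherwise $X$ is $(k+C,s)$-threaded, by Lemma~\ref{lem.deletion}. Consecutive cells of a thread are close, so $X-t$ has the same class for all cells $t$ of a thread. The coefficient of a top atom $\alpha_j$ in this class is $L_0$ minus the number of columns of $D_j$ that meet $t$. All cells of a thread therefore meet the same runs $D_j$, at most $s$ of them. Hence $m\leq s(k+C)$.
\end{proof}

\begin{proposition}\label{prop.small}
If some alphabet has infinitely many atoms and only finitely many letters of size at least $r$, then \eqref{eq.bound} holds.
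\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem.intermediate} with $k=\lceil B\sqrt n\log n\rceil$, where $B$ is a large constant. By Lemma~\ref{lem.close}(2), each run $i$ determines a partition $\kappa^{(i)}$ of $d_i$ such that its connected components have sizes $\kappa^{(i)}_1x_i\geq\kappa^{(i)}_2x_i\geq\cdots$. All but boundedly many atoms have size less than $r$. So there is a set $I$ of $m=\Omega(k)$ indices which share the same size $d_i\leq r-1$ and the same partition $\kappa$.

Let $\nu=\lfloor(n-sL_0M)/(r-1)\rfloor$. Given a partition $\lambda$ of $\nu$ with at most $m$ parts, put $x_i=L_0$ for $i\notin I$, and let the $x_i-L_0$ for $i\in I$ be the parts of $\lambda$, padded with zeros. Then $S(x)$ has size at most $n$. The multiset of sizes of its connected components is an isomorphism invariant, and it determines $\lambda$. Indeed, discard the fixed contribution of the runs outside $I$. The largest remaining size is $\kappa_1\max_{i\in I}x_i$; discard the contribution of that run, and repeat.

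At most $\nu\,p(\nu-m)$ partitions of $\nu$ have more than $m$ parts, as one sees by removing the first column of the diagram. For $B$ large, this is at most $p(\nu)/2$ by the estimate of Hardy and Ramanujan. So $(n+1)\ph_S(n)\geq p(\nu)/2$. Since $\nu=n/(r-1)-O(\sqrt n\log n)$, this gives \eqref{eq.bound}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition~\ref{prop.jump}]
Suppose first that the loose letters of size less than $r$ fall into infinitely many $\approx$-classes. By Lemma~\ref{lem.manyloose}, the alphabet of letters of size less than $r$ has infinitely many atoms, and Proposition~\ref{prop.small} applies.

Suppose now that there are finitely many such classes. If there are arbitrarily large connected letters, Proposition~\ref{prop.big} applies. Otherwise, by Lemmas~\ref{lem.connected}(2) and~\ref{lem.fewloose}, the connected letters of size at least $r$ fall into finitely many $\approx$-classes. Let $J$ be generated by representatives of these classes and by all letters of size less than $r$. Every word is $\approx$ to a word over $J$, so $J$ has infinitely many atoms, and Proposition~\ref{prop.small} applies again.
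\end{proof}

\section{Finite generation of the age algebra}\label{sec.algebra}

The age algebra $\QQ\A(R)$ consists of the functions from finite subsets of $R$ to $\QQ$ that are invariant under isomorphism and vanish on all large sets. The product is
\[
(fg)(Z)=\sum_{Z'\subseteq Z}f(Z')\,g(Z\setminus Z').
\]
It is graded by size, has the indicator functions $1_P$ of the isomorphism types as a basis, and depends only on the age. The algebra of a smaller age is its quotient by the span of the omitted types.

\begin{proof}[Proof of Theorem~\ref{thm.algebra}]
Write $A=\QQ\A(R)$.

\emph{Necessity.} Suppose that $A$ is generated in degrees at most $r$. Its Hilbert function $\ph_R$ is bounded by a polynomial. Let $R_r$ be the structure on the same set whose relations are the labelled isomorphism types of tuples of length at most $r$. Its age algebra is a subalgebra of $A$ containing the generators, so it equals $A$. Thus $R$ and $R_r$ have the same pairs of isomorphic finite subsets, and the same kernel. By Theorem~\ref{thm.arity} and directedness, $\A(R_r)$ is the age of a template. So the kernel is finite by Lemma~\ref{lem.kernel}(1).

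Now take $R'$ and $D$ as in $(*)$. The algebra $A'=\QQ\A(R')$ is finitely generated. Let $\mathfrak a$ be the ideal spanned by the types that do not embed into $R'-D$. All their copies in $R'$ meet $D$, so $\mathfrak a^{|D|+1}=0$. Each $\mathfrak a^j/\mathfrak a^{j+1}$ is a finitely generated graded module over $A'/\mathfrak a=\QQ\A(R'-D)$. Since $\ph_{R'-D}$ is non-decreasing, $(*)$ follows.

\emph{Sufficiency.} Write $\A(R)=\A(S,J)$ with $(S,J)$ normal, and use the notation of Subsection~\ref{sub.large}.

We first embed $A$ into a finitely generated algebra. By Lemma~\ref{lem.atoms}(2) and induction, if a function of words depends only on the class, then so does its M\"obius transform over subsets. Applied to $N_\beta N_\gamma$, this shows that the number of ways to split a word into two sets of classes $\beta$ and $\gamma$ depends only on its class. So the finitely supported functions on $\W(J)$ form an algebra $H$ for the product above.

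Let $t_i\in H$ be the indicator function of $\alpha_i$. The monomial $t^x$ is a positive multiple of the indicator function of $x$, plus terms whose classes have fewer atoms. Hence $H=\QQ[t_1,\dots,t_M]$. The isomorphism type of a set depends only on its trace on $F$ and on the class of the rest. So $A$ is a graded subalgebra of
\[
\widehat H=H[e_f\mid f\in F]/(e_f^2\mid f\in F),
\]
where $e_f$ is the indicator function of $\{f\}$.

We claim that for each nonzero $\tau\in\mathbb C^M$, some homogeneous element of $A$ of positive degree is nonzero at $t=\tau$, $e=0$. By the Nullstellensatz and the graded Nakayama lemma, $\widehat H$ is then a finite $A$-module. So $A$ is finitely generated, by the Artin--Tate lemma.

Let $I$ index the atoms that lie below some $\alpha_j$ with $\tau_j\neq0$. Let $J'$ be the alphabet generated by the $a_i$ with $i\in I$, and let $S'=S-F$. These letters generate the monoid of the template $(S',J')$, and we show that they generate it freely. If not, that template has fewer than $|I|$ atoms, and its age has $O(n^{|I|-1})$ types of size at most $n$. Realize this age by a substructure of $S'$, and add to it the finite set $D$ made of $F$ and of $L$ further columns for each top atom of $J$. By Proposition~\ref{prop.rigid}, the resulting structure has $\Omega(n^{|I|})$ types of size at most $n$. This contradicts $(*)$.

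So the normal template $(S',J')$ has the atoms $\alpha_i$, $i\in I$, with the same order. Let $I_0\subseteq I$ index its top atoms; note that $\tau_i\neq0$ for $i\in I_0$. Put $x=k\sum_{i\in I_0}\alpha_i$ and $P=S'(x)$. The group of $(S',J')$ fixes $x$. For large $k$, the structure $P$ lies outside the proper subclass of Corollary~\ref{cor.large}. By Proposition~\ref{prop.rigid}, $x$ is then the only class over $J'$ whose isomorphism type is $P$.

Restricting functions to the words over $J'$ in $S'$ amounts to setting all $e_f$, and all $t_i$ with $i\notin I$, equal to $0$. Under this restriction, $1_P$ becomes the indicator function of $x$. This is a nonzero multiple of $\prod_{i\in I_0}t_i^k$, because a top atom occurs only as a whole column. It does not vanish at $\tau$, which proves the claim.
\end{proof}

We close by recovering the two statements that motivated \cite{FT}.

\begin{corollary}[Falque and Thi\'ery]\label{cor.groups}
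The profile of a $P$-oligomorphic permutation group of an infinite set is eventually a quasi-polynomial and is asymptotic to some $an^k$. Its orbit algebra is finitely generated.
\end{corollary}

\begin{proof}
Let $R$ be the homogeneous structure whose relations are the orbits on tuples. Its profile and age algebra are those of the group. Its kernel lies in the union of the finite orbits, so it is finite. Theorem~\ref{thm.kernel} gives the first statement, and it remains to check $(*)$.

Suppose that $(*)$ fails for $R'$ and $D$. By Lemma~\ref{lem.wqo} and directedness, $\A(R')$ and $\A(R'-D)$ are ages of templates. So both profiles are asymptotic to monomials, and their ratio grows at least linearly. For large $n$, some finite $X\subseteq R$ of size at most $n$ therefore has $\Omega(n)$ pairwise non-isomorphic extensions in $\A(R)$ by at most $|D|$ points.

Fix $j$ and choose $j$ of these extensions. By homogeneity they can all be realized over $X$ inside $R$. Their union $X'$ has size at most $n+j|D|$, and each of them is obtained from $X'$ by deleting at most $j|D|$ points. In the age of a template, such deletions from a given $X'$ produce a number of types that is bounded independently of $X'$. So each type of $X'$ arises from boundedly many choices, and there are $\Omega(n^j)$ types of size at most $n+j|D|$. As $j$ is arbitrary, this contradicts the polynomial bound.
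\end{proof}

\end{document}
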